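\documentclass[12pt]{amsart}
\usepackage[vmargin=2.6cm,hmargin=2.2cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\D}{\mathbb D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Comparison characterizes BSDEs with jumps]{Comparison characterizes BSDEs with jumps: nonlinear expectations without domination in arbitrary filtrations}
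\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to the comparison theorem for backward stochastic differential equations (BSDEs). In an arbitrary filtration, every time-consistent, cash-additive nonlinear expectation that is strictly monotone and continuous along monotone sequences is the solution operator of a uniquely solvable BSDE. No domination, convexity or growth condition is assumed. The semimartingale property, a nonlinear Doob--Meyer decomposition and the quadratic growth of the generator are all conclusions. In a Wiener--Poisson filtration the generator is a continuous function of the integrands which satisfies the jump condition $\gamma\geq-1$, and our continuity axiom is necessary and sufficient for such a representation. This removes the domination hypothesis from the representation problem of Coquet, Hu, M\'emin and Peng.
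\end{abstract}

\maketitle

\subsection*{Keywords:} Backward stochastic differential equations with jumps, comparison theorem, nonlinear expectation, quadratic growth, semimartingale, Doob--Meyer decomposition.
\subsection*{Mathematics Subject Classification (2020):} 60H10. 60H30. 60G48. 91G70.

\section{Introduction}

Nonlinear backward stochastic differential equations (BSDEs) were introduced by Pardoux and Peng \cite{PP}, and equations with jumps (BSDEJs) by Tang and Li \cite{TL}. Much of their theory rests on the comparison theorem: ordered terminal values have ordered solutions. In the presence of jumps this needs a one-sided condition on the generator, whose weakest form is usually written $\gamma\geq-1$; see Barles, Buckdahn and Pardoux \cite{BBP}, Royer \cite{Royer}, and Quenez and Sulem \cite{QS}. Comparison also gives a way out of the Lipschitz class. Kobylanski \cite{Ko} combined it with monotone approximation to solve equations of quadratic growth.

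Hu, Shi and Xu \cite{HSX} proved comparison theorems for systems of BSDEJs under the condition $\gamma\geq-1$. By monotone approximation they then solved the coupled Riccati equations of cone-constrained linear-quadratic control in a Wiener--Poisson filtration. For the mean-variance problem, Czichowsky and Schweizer \cite{CS} had derived these equations in general semimartingale models.

The BSDE approach starts from a generator with a particular structure. It then shows that the solution map is time consistent, preserves order and passes to monotone limits. One would like to know whether the structure is merely convenient, or whether these three properties force it.

This is the representation problem raised by Coquet, Hu, M\'emin and Peng \cite{CHMP}: is every sufficiently regular filtration-consistent nonlinear expectation given by a BSDE? They proved this for cash-additive expectations in a Brownian filtration under \emph{domination}, which bounds differences of the expectation by the solution of a BSDE with generator $\mu|z|$. Under similar conditions, the result was extended to dynamic evaluations by Peng \cite{Peng}, to jumps by Royer \cite{Royer}, and to general probability spaces by Cohen \cite{Cohen}. Hu, Ma, Peng and Yao \cite{HMPY} treated quadratic expectations under several domination conditions. Zheng \cite{Zheng} assumed either a locally Lipschitz domination or an absolute continuity condition. In each case some regularity of BSDE type is part of the hypothesis.

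A second line of work uses convexity. Bion-Nadal \cite{BN} obtained c\`adl\`ag versions of convex dynamic risk measures. Their penalty functions were identified by Delbaen, Peng and Rosazza Gianin \cite{DPR}, and with jumps by Tang and Wei \cite{TW}. For deterministic convex generators, Delbaen, Hu and Bao \cite{DHB} showed that quadratic growth is the threshold for solvability. In discrete time, generators come directly from backward recursion; see Cheridito and Kupper \cite{CK}.

In this paper we solve the representation problem without domination or convexity. To the qualitative axioms of \cite{CHMP} we add only the monotone convergence property. Theorem \ref{thm:general} gives the representation and a nonlinear Doob--Meyer decomposition in every filtration. Theorem \ref{thm:WP} shows that in a Wiener--Poisson filtration, possibly of infinite activity, the equation is an ordinary BSDEJ with a continuous generator of quadratic growth satisfying $\gamma\geq-1$. It also shows that monotone convergence is necessary for this conclusion. To our knowledge these results are new even for a Brownian filtration.

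The main difficulty is to obtain an estimate from qualitative axioms. Nonlinear martingales cannot be added, rescaled or averaged; one can only switch between them. We first show that a nonlinear supermartingale cannot promise an almost certain gain after a stopping time. A pigeonhole argument turns this into a bound on its drift in terms of its variance (Lemma \ref{lem:Q}). Both the semimartingale property and the generator come from that bound.

Several ingredients have predecessors. Switching is a nonlinear counterpart of Delbaen's m-stability \cite{Delbaen}. Beiglb\"ock, Schachermayer and Veliyev \cite{BSV} proved the semimartingale property by trading on the sign of a discrete drift; see also Kardaras and Platen \cite{KP}. Passing from a local operator to a pointwise function with a growth bound follows the theory of superposition operators \cite{AZ}. The necessity part of Theorem \ref{thm:WP} adapts the monotone stability arguments of \cite{Ko,BE,EMN}.

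Section \ref{sec:general} treats arbitrary filtrations and Section \ref{sec:WP} the Wiener--Poisson case. Section \ref{sec:app} derives necessary conditions for comparison theorems and relates them to \cite{HSX}. The necessity part of Theorem \ref{thm:WP} is proved in Appendix \ref{app}.

\section{Valuations and BSDEs in an arbitrary filtration}\label{sec:general}

Let $(\Omega,\cF,(\cF_t)_{t\leq T},\PP)$ satisfy the usual conditions, with $\cF_0$ trivial, and write $L^\infty_t=L^\infty(\cF_t)$. Stopping times take values in $[0,T]$ unless the value $\infty$ is explicitly allowed. A stopping time is \emph{simple} if it takes finitely many values. We write $X^\tau$ for a stopped process, $H\cdot X$ for a stochastic integral, and ucp for uniform convergence in probability. Put
\begin{align*}
\cM&=\{\text{c\`adl\`ag local martingales, null at $0$, with bounded jumps}\},\\
\cA&=\{\text{c\`adl\`ag predictable processes of finite variation, null at $0$}\}.
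\end{align*}
For $A\in\cA$, let $A=A^+-A^-$ be the Jordan decomposition and $\|A\|_t=A^+_t+A^-_t$. Every $A\in\cA$ is locally bounded. We use the following classical facts.
\begin{itemize}
\item[(S1)] A semimartingale with $|\Delta X|\leq R$ has a unique decomposition $X=X_0+M+A$ with $M\in\cM$ and $A\in\cA$. Moreover $|\Delta A|\leq R$, $|\Delta M|\leq2R$, and $\E\br M_\tau\leq\E[X]_\tau$ for every stopping time $\tau$ \cite[I.4.24, I.4.49]{JS}.
\item[(S2)] If $A,C\in\cA$, $C$ is increasing and $\mathrm dA\ll\mathrm dC$, then the density can be chosen predictable \cite[I.3.13]{JS}. Hence Hahn and Lebesgue decompositions in $\cA$ are given by predictable sets.
\item[(S3)] If $M^k\in\cM$ and $\br{M^k}_T\to0$ in probability, then $M^k\to0$ ucp \cite[I.3.30]{JS}.
\item[(S4)] (Bichteler--Dellacherie.) An adapted c\`adl\`ag process $X$ is a semimartingale if the sums $\sum_jH_j(X_{t_{j+1}}-X_{t_j})$, over all deterministic grids and all $\cF_{t_j}$-measurable $|H_j|\leq1$, are bounded in probability \cite[VIII.80]{DM}.
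\end{itemize}

\subsection{The representation theorem}

\begin{definition}
A \emph{valuation} is a family of maps $V_t:L^\infty_T\to L^\infty_t$, $t\in[0,T]$, with the following properties.
\begin{itemize}
\item[(V1)] Cash additivity: $V_t[0]=0$, and $V_t[\xi+\eta]=V_t[\xi]+\eta$ for $\eta\in L^\infty_t$.
\item[(V2)] Time consistency: $V_s[V_t[\xi]]=V_s[\xi]$ for $s\leq t$.
\item[(V3)] Strict comparison: if $\xi\leq\xi'$, then $V_t[\xi]\leq V_t[\xi']$ for all $t$. If in addition $V_0[\xi]=V_0[\xi']$, then $\xi=\xi'$.
\item[(V4)] Monotone convergence: $V_0[\xi_k]\to V_0[\xi]$ for every uniformly bounded monotone sequence $(\xi_k)$ with limit $\xi$.
\end{itemize}
\end{definition}

Axioms (V1)--(V3) describe the cash-additive filtration-consistent expectations of \cite{CHMP}, on bounded random variables. The domination condition of \cite{CHMP} implies (V4).

A uniformly bounded adapted process $X$, indexed by a subset of $[0,T]$, is a \emph{$V$-supermartingale} if $V_s[X_t]\leq X_s$ for $s\leq t$. An adapted c\`adl\`ag process with bounded jumps is a \emph{local $V$-supermartingale} if $X^\tau$ is a $V$-supermartingale whenever $X^\tau$ is bounded. Submartingales and martingales are defined in the same way.

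\begin{theorem}\label{thm:general}
Let $V$ be a valuation. Then every process $V_\cdot[\xi]$ has a c\`adl\`ag version, which is a semimartingale. There is a map $G:\cM\to\cA$ with the following properties.
\begin{enumerate}
\item \emph{Locality.} $G(\one_\Gamma\cdot M)=\one_\Gamma\cdot G(M)$ for every predictable set $\Gamma$, and $\mathrm dG(M)\ll\mathrm d\br M$.
\item \emph{Continuity.} If $|\Delta M^k|\leq R$ and $\br{M^k-M}_T\to0$ in probability, then $\|G(M^k)-G(M)\|_T\to0$ in probability.
\item \emph{Quadratic growth.} For all $R,\delta>0$ there is a constant $c$ such that
\begin{equation}\label{growth}
\PP\big(\|G(M)\|_T>c(1+\E\br M_T)\big)\leq\delta\quad\text{whenever }|\Delta M|\leq R.
\end{equation}
\item \emph{Representation.} For every $\xi\in L^\infty_T$, the BSDE
\begin{equation}\label{BSDE}
Y_t=\xi+G_T(M)-G_t(M)-(M_T-M_t),\qquad t\in[0,T],
\end{equation}
has exactly one solution with $Y$ adapted, c\`adl\`ag and bounded and $M\in\cM$. It satisfies $Y_t=V_t[\xi]$.
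\item \emph{Doob--Meyer decomposition.} A bounded adapted c\`adl\`ag process $X$ is a $V$-supermartingale if and only if $X=X_0+M-G(M)-K$ with $M\in\cM$ and $K\in\cA$ increasing. The pair $(M,K)$ is unique.
\end{enumerate}
Properties \textup{(1)} and \textup{(4)} determine $G$.
\end{theorem}

The proof takes the rest of this section. The family $\overline V_t[\xi]=-V_t[-\xi]$ is also a valuation, so each statement about supermartingales has a counterpart for submartingales.

\subsection{Path regularity and switching}

For $B\in\cF_t$ we have
\begin{equation}\label{local}
\xi\leq\xi'\text{ on }B\quad\Longrightarrow\quad V_t[\xi]\leq V_t[\xi']\text{ on }B,
\end{equation}
because $\xi\leq\xi'+c\one_{B^c}$ for a constant $c$.

Call $\Gamma$ \emph{elementary} if it is a finite union of sets $B\times(s,t]$, where $B\in\cF_s$ and $s,t$ lie in the index set. For such $\Gamma$ and for $V$-supermartingales $X,X'$,
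\begin{equation}\label{switch}
\one_\Gamma\cdot X+\one_{\Gamma^c}\cdot X'\quad\text{is a $V$-supermartingale.}
\end{equation}
Between two consecutive endpoints this follows from (V1) and \eqref{local}. Across endpoints it follows from (V2) and monotonicity.

For a simple stopping time $\sigma$, put $V_\sigma[\xi]=\sum_t\one_{\{\sigma=t\}}V_t[\xi]$. Then (V1) and \eqref{local} hold with $\sigma$ in place of $t$. Taking $X'=0$ in \eqref{switch} shows that $X^\tau$ is a $V$-supermartingale for simple $\tau$. Therefore
\begin{equation}\label{optional}
V_\sigma[X_\tau]\leq X_\sigma\qquad\text{and}\qquad V_\sigma[V_\tau[\xi]]=V_\sigma[\xi]
\end{equation}
for simple $\sigma\leq\tau$.

\begin{lemma}\label{lem:max}
Let $D\subset[0,T]$ be countable. If $(\xi_k)$ is uniformly bounded and $\xi_k\to\xi$ in probability, then $\sup_{t\in D}|V_t[\xi_k]-V_t[\xi]|\to0$ in probability.
\end{lemma}
\begin{proof}
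By passing to subsequences we may assume a.s.\ convergence. By considering $\sup_{j\geq k}\xi_j$ and $\inf_{j\geq k}\xi_j$, and using $\overline V$, we may assume $\xi_k\downarrow\xi$. For $\ep>0$, the events
\[
B_k=\Big\{\sup_{t\in D}\big(V_t[\xi_k]-V_t[\xi]\big)>\ep\Big\}
\]
decrease to an event $B$.

Fix $k$ and finite sets $D_m\uparrow D$, and define $B_{k,m}$ in the same way with $D_m$ in place of $D$. Let $\tau$ be the first point of $D_m$ at which the difference exceeds $\ep$, with $\tau=T$ if there is none. Then $B_{k,m}\in\cF_\tau$ and
\[
V_\tau[\xi_k]\geq V_\tau[\xi]+\ep\one_{B_{k,m}}=V_\tau[\xi+\ep\one_{B_{k,m}}].
\]
Apply $V_0$ and let $m\to\infty$. By \eqref{optional} and (V4),
\[
V_0[\xi_k]\geq V_0[\xi+\ep\one_{B_k}]\geq V_0[\xi+\ep\one_B].
\]
Letting $k\to\infty$ gives $V_0[\xi]\geq V_0[\xi+\ep\one_B]$. Hence $\PP(B)=0$ by (V3).
\end{proof}

In particular, $V$-supermartingales are stable under uniformly bounded convergence in probability at each time. The next lemma rules out almost certain gains.

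\begin{lemma}\label{lem:gain}
For all $R,b,\delta>0$ there is $\theta\in(0,1]$ with the following property. Let $\sigma$ be a simple stopping time, let $B\in\cF_\sigma$, and let $\zeta\in L^\infty_T$ satisfy $\zeta\geq-R$ and $V_\sigma[\zeta]\leq0$. If $\PP(B\cap\{\zeta<b\})\leq\theta$, then $\PP(B)\leq\delta$.
\end{lemma}
\begin{proof}
Put $C=B\cap\{\zeta<b\}$. On $B$ we have $\zeta\geq b-(R+b)\one_C$, and hence $V_\sigma[-(R+b)\one_C]\leq-b$. If the lemma were false, there would be events $C_k$ with $\PP(C_k)\to0$ and simple stopping times $\sigma_k$ such that
\[
\PP\big(V_{\sigma_k}[-(R+b)\one_{C_k}]\leq-b\big)>\delta.
\]
This contradicts Lemma \ref{lem:max}, with $D$ the set of all values of the $\sigma_k$.
\end{proof}

\begin{lemma}\label{lem:cadlag}
The process $Y=V_\cdot[\xi]$ has a c\`adl\`ag version. Define $V_\sigma[\xi]=Y_\sigma$ using this version. Then \textup{(V1)}, \eqref{local} and Lemma \ref{lem:gain} hold at arbitrary stopping times, and Lemma \ref{lem:max} holds with $D=[0,T]$. If $X$ is a c\`adl\`ag $V$-supermartingale, so is $X^\tau$, and \eqref{optional} holds for arbitrary $\sigma\leq\tau$.
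\end{lemma}
\begin{proof}
Let $D_m=\{jT2^{-m}:0\leq j\leq2^m\}$ and $D=\bigcup_mD_m$. Suppose that for some $a<a'$ and $\delta>0$, the process $Y$ upcrosses $[a,a']$ infinitely often along $D$ with probability greater than $\delta$. Given $n$, choose $m$ so that there are at least $n$ upcrossings along $D_m$ with probability greater than $\delta$.

Let $\sigma_j,\tau_j\in D_m\cup\{\infty\}$ be the successive times at which $Y\leq a$ and then $Y\geq a'$. The events $\{\sigma_j<\infty=\tau_j\}$, $1\leq j\leq n$, are disjoint, so one of them has probability at most $1/n$. For this $j$ put
\[
\sigma=\sigma_j\wedge T,\qquad B=\{\sigma_j<\infty\},\qquad\zeta=Y_{\tau_j\wedge T}-Y_\sigma.
\]
Then $V_\sigma[\zeta]=0$, $|\zeta|\leq2\|\xi\|_\infty$, $\PP(B)>\delta$ and $\PP(B\cap\{\zeta<a'-a\})\leq1/n$. For large $n$ this contradicts Lemma \ref{lem:gain}.

Thus almost all paths have one-sided limits along $D$. For $t<T$ and $t_k\downarrow t$ in $D\cap(t,T]$, Lemma \ref{lem:max} gives
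\[
Y_t=V_t[Y_{t_k}]\to V_t[Y_{t+}]=Y_{t+},
\]
since $Y_{t+}$ is $\cF_t$-measurable. This yields the c\`adl\`ag version, and with it Lemma \ref{lem:max} for $D=[0,T]$.

Approximating a stopping time from above by simple ones extends (V1) and \eqref{local}. The proof of Lemma \ref{lem:gain} then applies unchanged. The same approximation shows that $X^\tau$ is a $V$-supermartingale. So $V_t[X_\tau]\leq X_{\tau\wedge t}$ for all $t$. Both sides are c\`adl\`ag, and evaluating at $\sigma$ gives \eqref{optional}.
\end{proof}

\begin{lemma}\label{lem:rules}
The following statements hold.
\begin{itemize}
\item[(a)] A ucp limit of local $V$-supermartingales with a common jump bound is a local $V$-supermartingale.
\item[(b)] If two semimartingales $X,X'$ are local $V$-supermartingales and $\Gamma$ is predictable, then $\one_\Gamma\cdot X+\one_{\Gamma^c}\cdot X'$ is a local $V$-supermartingale.
\item[(c)] If $X$ is a local $V$-supermartingale, $X'$ is a local $V$-submartingale, $X_0=X'_0$ and $X\geq X'$, then $X=X'$.
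\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $X^k\to X$ ucp. For $m>|X_0|$ put
\[
\tau=\inf\{t:|X_t|\geq m\}\wedge T,\qquad\tau_k=\inf\{t:|X^k_t|\geq m+1\}\wedge\tau.
\]
The processes $(X^k)^{\tau_k}$ are uniformly bounded and $\PP(\tau_k=\tau)\to1$. So $X^\tau$ is a $V$-supermartingale. If $X^\sigma$ is bounded, let $m\to\infty$ in $X^{\sigma\wedge\tau}$.

(b) By stopping and (a), we may assume that $X$ and $X'$ are bounded. The claim holds for elementary sets by \eqref{switch}. By (a) and dominated convergence for stochastic integrals, the sets for which it holds form a monotone class.

(c) If $X^\tau$ and $(X')^\tau$ are bounded, then $V_0[X_{\tau\wedge t}]\leq X_0\leq V_0[X'_{\tau\wedge t}]$. So $X_{\tau\wedge t}=X'_{\tau\wedge t}$ by (V3).
\end{proof}

\subsection{The drift estimate and the semimartingale property}

\begin{lemma}\label{lem:Q}
For all $R,\delta>0$ there is a constant $c$ with the following property. Let $X=X_0+M+A$ be a semimartingale as in \textup{(S1)}, with $|\Delta X|\leq R$, which is a local $V$-supermartingale. Then
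\[
\PP\big(A^+_T>c(1+\E\br M_T)\big)\leq\delta.
\]
The same bound holds for the Doob decomposition of a $V$-supermartingale on any finite grid from $0$ to $T$, if its one-step increments are bounded by $R$.
\end{lemma}
\begin{proof}
The proof is the same in both cases; on a grid, \eqref{switch} replaces Lemma \ref{lem:rules}(b). Assume $\E\br M_T<\infty$. Choose a predictable $\Gamma$ with $\one_\Gamma\cdot A=A^+$. Replacing $X$ by $\one_\Gamma\cdot X$, we may assume that $A$ is increasing.

Define $\sigma_0=0$ and, with $\inf\emptyset=\infty$,
\begin{gather*}
\sigma_{j+1}=\inf\{t\in(\sigma_j,T]:A_t-A_{\sigma_j}\geq2\},\qquad M^j=M^{\sigma_{j+1}}-M^{\sigma_j},\\
\rho_j=\inf\{t:|M^j_t|>1\}\wedge\sigma_{j+1}\wedge T,\qquad\zeta_j=X_{\rho_j}-X_{\sigma_j\wedge T},\qquad B_j=\{\sigma_j<\infty\}.
\end{gather*}
The process $\one_{(\sigma_j\wedge T,\rho_j]}\cdot X$ takes values in $[-1-R,3+R]$, so it is a $V$-supermartingale. Hence $\zeta_j\geq-1-R$ and $V_{\sigma_j\wedge T}[\zeta_j]\leq0$.

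If $\sigma_{j+1}<\infty$ and $\sup_t|M^j_t|\leq1$, then $\zeta_j\geq1$. By Doob's inequality,
\[
\sum_j\PP(B_j\cap\{\zeta_j<1\})\leq\sum_j\Big(\PP(\sigma_j<\infty=\sigma_{j+1})+\E\br{M^j}_T\Big)\leq1+\E\br M_T.
\]
Take $\theta$ from Lemma \ref{lem:gain} for the parameters $(1+R,1,\delta)$, and put $n=\lceil(1+\E\br M_T)/\theta\rceil$. Some $j<n$ satisfies $\PP(B_j\cap\{\zeta_j<1\})\leq\theta$. Therefore $\PP(B_n)\leq\PP(B_j)\leq\delta$. Outside $B_n$ we have $A_T\leq n(2+R)$, so $c=2(2+R)/\theta$ works.
\end{proof}

\begin{lemma}\label{lem:semi}
Every local $V$-supermartingale is a semimartingale.
\end{lemma}
\begin{proof}
By stopping, assume $|X|\leq R/2$. Fix $\delta>0$, take $c$ from Lemma \ref{lem:Q}, and put $\ep=1/(8c)$. A c\`adl\`ag path moves by more than $\ep$ on only a bounded number of non-overlapping intervals. Choose $n$ so that, with probability at least $1-\delta$, this bound is less than $n$. Since $4\ep c=1/2$, we can choose $L$ so large that
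\begin{equation}\label{choiceL}
c(1+L')<L,\qquad\text{where }L'=R^2(n+1)+2\ep(2L+3R).
\end{equation}

Take any grid $0=t_0<\dots<t_J=T$. Write $X_j=X_{t_j}$, and let $X=X_0+M+A$ be the Doob decomposition on the grid. Put $U_0=X_0$. Put $U_j=U_{j-1}$ if $|X_j-U_{j-1}|\leq\ep$; otherwise \emph{reset} $U_j=X_j$. Then $|X_j-U_j|\leq\ep$ for all $j$.

Let $\tau$ be the first index at which the $n$-th reset occurs or $A^+\geq L$, with $\tau=J$ if there is none. We have $A^+_\tau\leq L+R$ and $|\E A_\tau|\leq R$, so $\E\|A\|_\tau\leq2L+3R$. Sum the identity
\[
(X_{j+1}-X_j)^2=\big[(X_{j+1}-U_j)^2-(X_j-U_j)^2\big]-2(X_j-U_j)(X_{j+1}-X_j)
\]
over $j<\tau$. The square brackets telescope between resets, so their sum is at most $R^2(n+1)$. Consequently
\[
\E\br M_\tau\leq\E\sum_{j<\tau}(X_{j+1}-X_j)^2\leq R^2(n+1)+2\ep\,\E\|A\|_\tau\leq L'.
\]
Lemma \ref{lem:Q} for $X^\tau$ and \eqref{choiceL} give $\PP(A^+_\tau\geq L)\leq\delta$. Hence $\PP(\tau<J)\leq2\delta$.

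For a predictable $H$ on the grid with $|H|\leq1$, we have $\E|(H\cdot X)_\tau|\leq L'':=\sqrt{L'}+2L+3R$. Thus $\PP(|(H\cdot X)_J|>L''/\delta)\leq3\delta$. The constant $L''$ does not depend on the grid, so (S4) applies.
\end{proof}

\subsection{Construction of the generator}

Let $\cM_0$ be the set of $M\in\cM$ such that $M-G$ is a local $V$-martingale for some $G\in\cA$. We show that $G$ is unique, that $\cM_0$ is closed, and finally that $\cM_0=\cM$.

\begin{lemma}\label{lem:basic}
The following statements hold.
\begin{itemize}
\item[(a)] Let $X$ be a local $V$-supermartingale and $X'$ a local $V$-martingale with $X-X'\in\cA$. Then $X-X'$ is decreasing. In particular, for $M\in\cM_0$ the process $G=G(M)$ is unique, and $G(0)=0$.
\item[(b)] If $M,M'\in\cM_0$ and $\Gamma$ is predictable, then $\one_\Gamma\cdot M+\one_{\Gamma^c}\cdot M'\in\cM_0$. Its image under $G$ is $\one_\Gamma\cdot G(M)+\one_{\Gamma^c}\cdot G(M')$.
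\item[(c)] If $M\in\cM_0$ and $|\Delta M|\leq R$, then $|\Delta G(M)|\leq R$, $\mathrm dG(M)\ll\mathrm d\br M$, and \eqref{growth} holds.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $\Gamma$ be a predictable set on which $\mathrm d(X-X')\geq0$ and off which $\mathrm d(X-X')\leq0$. Then $\one_\Gamma\cdot X\geq\one_\Gamma\cdot X'$. These two processes coincide by Lemma \ref{lem:rules}(b),(c).

(b) This follows from Lemma \ref{lem:rules}(b).

(c) Put $X=M-G(M)$ and $\Gamma=\{\Delta G(M)<-R\}$. The local $V$-martingale $\one_\Gamma\cdot X$ is a finite sum of strictly positive jumps. It vanishes by Lemma \ref{lem:rules}(c), so $\Gamma$ is evanescent. The upper bound is symmetric.

If $\Gamma$ is predictable and $\one_\Gamma\cdot\br M=0$, then $\one_\Gamma\cdot G(M)=G(0)=0$. Absolute continuity follows from (S2). For \eqref{growth}, apply Lemma \ref{lem:Q} to $(X,V)$ and to $(-X,\overline V)$.
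\end{proof}

\begin{lemma}\label{lem:closed}
Let $M^k\in\cM_0$ and $M\in\cM$. Suppose that $|\Delta M^k|\leq R$ and $\br{M^k-M}_T\to0$ in probability. Then $M\in\cM_0$ and $\|G(M^k)-G(M)\|_T\to0$ in probability.
\end{lemma}
\begin{proof}
It suffices to prove this along a further subsequence of any given subsequence. So we may assume that
\[
S=\br M+\sum_k\br{M^k-M}
\]
is finite, and hence belongs to $\cA$. Put $C=\sum_k2^{-k}\arctan\br{M^k}$. By Lemma \ref{lem:basic}(c) and (S2), we have $G(M^k)=g^k\cdot C$ with $g^k$ predictable.

For a predictable index $\kappa$ taking finitely many values, put $M^\kappa=\sum_k\one_{\{\kappa=k\}}\cdot M^k$. Then $M^\kappa\in\cM_0$, $|\Delta M^\kappa|\leq R$ and $G(M^\kappa)=g^\kappa\cdot C$. If $\kappa\geq j$, then
\begin{equation}\label{kappa}
\br{M^\kappa-M}\leq\sum_{k\geq j}\br{M^k-M},\qquad\br{M^\kappa}\leq2S.
\end{equation}
Let $\tau$ be a stopping time with $S_\tau$ bounded. By \eqref{growth}, the variables $\int_0^\tau|g^\kappa|\dd C$ are bounded in probability, uniformly in $\kappa$. Choose $\kappa$ attaining $\max_{k\leq m}|g^k|$ and let $m\to\infty$. Since $S$ is locally bounded, we obtain
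\begin{equation}\label{dom}
\int_0^T\sup_k|g^k|\dd C<\infty\quad\text{a.s.}
\end{equation}

Put $\overline g=\limsup_kg^k$ and $\underline g=\liminf_kg^k$. Let $\kappa_j$ attain $\max_{j\leq k\leq m_j}g^k$. By \eqref{dom}, if $m_j$ grows fast enough, then $\int_0^T|g^{\kappa_j}-\overline g|\dd C\to0$ in probability. Together with \eqref{kappa} and (S3), this gives
\[
M^{\kappa_j}-G(M^{\kappa_j})\to M-\overline g\cdot C\quad\text{ucp}.
\]
The processes on the left have jumps bounded by $2R$. By Lemma \ref{lem:rules}(a), $M\in\cM_0$ and $G(M)=\overline g\cdot C$. The same argument with minima gives $G(M)=\underline g\cdot C$. Hence $g^k$ converges $\mathrm dC$-a.e., almost surely, and \eqref{dom} gives convergence in variation.
\end{proof}

\begin{lemma}\label{lem:all}
We have $\cM_0=\cM$.
\end{lemma}
\begin{proof}
Let $M\in\cM$ and $\Gamma=\{\Delta\br M>0\}$. By Lemma \ref{lem:basic}(b), we may treat $\one_\Gamma\cdot M$ and $\one_{\Gamma^c}\cdot M$ separately.

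\emph{Step 1: predictable jumps.} The set $\Gamma$ is a countable disjoint union of graphs $[\tau]$ of predictable times with values in $(0,T]\cup\{\infty\}$. For one such time, put $\zeta=\Delta M_\tau\one_{\{\tau\leq T\}}$ and $Y=V_\cdot[\zeta]$. Since $Y_{\tau\wedge T}=\zeta$,
\[
\one_{[\tau]}\cdot Y=\one_{[\tau]}\cdot M-Y_{\tau-}\one_{[\tau,T]}.
\]
The left side is a local $V$-martingale and the last term belongs to $\cA$. So $\one_{[\tau]}\cdot M\in\cM_0$. Lemmas \ref{lem:basic}(b) and \ref{lem:closed} now give $\one_\Gamma\cdot M\in\cM_0$.

\emph{Step 2: an approximation.} It remains to treat $M$ with continuous $\br M$. By stopping and Lemma \ref{lem:closed}, assume that $|M|\leq R$ and that $\br M$ is bounded. For $k\geq1$ put $t_j=jT/k$ and
\[
Y^j=V_\cdot[M_{t_j}],\qquad X^k=\sum_{j=1}^k\one_{(t_{j-1},t_j]}\cdot Y^j,\qquad D^k=\sum_{j=1}^k\one_{[t_{j-1},t_j)}\,(Y^j-M).
\]
Then $X^k$ is a $V$-martingale with jumps bounded by $2R$. Write $X^k=M^k+A^k$ as in (S1). Thus $M^k\in\cM_0$, $|\Delta M^k|\leq4R$ and $A^k=-G(M^k)$.

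We claim that $D^k\to0$ ucp. For $\ep>0$ put $\rho=\inf\{t:|D^k_t|\geq\ep\}\wedge T$. Let $\rho^+$ be the first grid point strictly after $\rho$, with $\rho^+=T$ if $\rho=T$. By (V1) and \eqref{local},
\[
D^k_\rho=V_\rho[M_{\rho^+}-M_\rho].
\]
As $\br M$ is continuous and bounded, $\E|M_{\rho^+}-M_\rho|^2\to0$ when $k\to\infty$. Lemma \ref{lem:max} shows that $D^k_\rho\to0$ in probability. But $|D^k_\rho|\geq\ep$ on $\{\rho<T\}$, so $\PP(\rho<T)\to0$. This proves the claim. Since $|D^k|\leq2R$, we also have $e_k:=\E\sup_t|D^k_t|^2\to0$.

\emph{Step 3: convergence of the martingale parts.} Integrate $(Y^j-M)^2$ by parts on each grid interval. As $Y^j-M$ vanishes at $t_j$, we get
\begin{equation}\label{ibp}
[X^k-M]_t\leq\sup_s|D^k_s|^2-2\int_0^tD^k_{s-}\dd(X^k-M)_s.
\end{equation}
Fix $\delta>0$, take $c$ from \eqref{growth} for $(4R,\delta)$, and choose $L>c(5+2\E\br M_T)$. Let $\ep$ satisfy $2\ep(L+2R)\leq1$, and put $\tau=\rho\wedge\inf\{t:\|A^k\|_t\geq L\}$.

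We have $|D^k_-|\leq\ep$ on $(0,\tau]$ and $\|A^k\|_\tau\leq L+2R$. Take expectations in \eqref{ibp}, after localizing the integral against $M^k-M$. By (S1),
\begin{equation}\label{small}
\E\br{M^k-M}_\tau\leq\E[X^k-M]_\tau\leq e_k+2\ep(L+2R).
\end{equation}
For large $k$ it follows that $\E\br{M^k}_\tau\leq4+2\E\br M_T$. Then \eqref{growth} gives $\PP(\|A^k\|_\tau\geq L)\leq\delta$, so $\limsup_k\PP(\tau<T)\leq\delta$.

Let $k\to\infty$, then $\ep\to0$, then $\delta\to0$. By \eqref{small}, $\br{M^k-M}_T\to0$ in probability. Lemma \ref{lem:closed} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The first assertion follows from Lemmas \ref{lem:cadlag} and \ref{lem:semi}. By Lemma \ref{lem:all}, $G$ is defined on all of $\cM$. Properties (1)--(3) are contained in Lemmas \ref{lem:basic} and \ref{lem:closed}.

For (4), decompose $Y=V_\cdot[\xi]$ as $Y_0+M+A$. By the definition of $G$ we have $A=-G(M)$, so $(Y,M)$ solves \eqref{BSDE}. Conversely, for any bounded solution, $Y=Y_0+M-G(M)$ is a bounded local $V$-martingale. Hence $Y_t=V_t[\xi]$, and $M$ is unique by (S1).

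For (5), let $X$ be a c\`adl\`ag $V$-supermartingale. By Lemma \ref{lem:semi} we can write $X=X_0+M+A$. Lemma \ref{lem:basic}(a), with $X'=X_0+M-G(M)$, shows that $K=X'-X$ is increasing. Uniqueness follows from (S1).

Conversely, let $X=X'-K$ with $K\in\cA$ increasing. Stop so that $X'$ and $K$ are bounded. Then $V_s[X_t]\leq V_s[X'_t-K_s]=X_s$, and the stopping is removed by Lemma \ref{lem:max}.

Finally, let $G'$ also satisfy (1) and (4). Given $M\in\cM$, choose $\tau$ so that $(M-G(M))^\tau$ is bounded. This $V$-martingale solves \eqref{BSDE} with $G'$. By (S1) and (1), $G(M)^\tau=G'(M^\tau)=G'(M)^\tau$. Hence $G'=G$.
\end{proof}

\begin{remark}
Cash additivity, strictness and monotone convergence are each needed, already in the filtration of a real Brownian motion $W$. There, by property (1), solutions of \eqref{BSDE} are continuous.

(a) The family $V_t[\xi]=\E[\xi^3|\cF_t]^{1/3}$ satisfies (V2)--(V4). One of its martingales is the cube root of a stopped Brownian motion, which is not a semimartingale \cite[Chapter IV, Theorem 71]{Protter}.

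(b) Let $B=\{W_T>0\}$. Put $V_t[\xi]=\E[\xi\one_B|\cF_t]/\PP(B|\cF_t)$ for $t<T$, and $V_T[\xi]=\xi$. Only the strictness in (V3) fails. We have $V_t[\one_B]=1$ for $t<T$, so this process jumps at $T$ on $B^c$.

(c) Let $t_k\uparrow T$ strictly, and let $B_k\in\sigma(W_{t_{k+1}}-W_{t_k})$ have probability $4^{-k}$, $k\geq1$. For $t<T$, let $\mu_t[\xi]$ be the weak$^*$ limit of $4^k\E[\xi\one_{B_k}|\cF_t]$ along a fixed free ultrafilter. Put $V_t[\xi]=\frac12(\E[\xi|\cF_t]+\mu_t[\xi])$ and $V_T[\xi]=\xi$. For $s\leq t<T$ we have $\E[\mu_t[\xi]|\cF_s]=\mu_s[\xi]$, and $\mu_s=\E[\,\cdot\,|\cF_s]$ on $L^\infty_t$. So (V1)--(V3) hold. For $\xi=\one_{\bigcup B_k}$ we have $V_t[\xi]\geq\frac12$ for all $t<T$, although $\PP(\xi=0)\geq\frac23$.
\end{remark}

\section{BSDEs with jumps in a Wiener--Poisson filtration}\label{sec:WP}

Now let the filtration be the augmented one generated by a $d$-dimensional Brownian motion $W$ and an independent Poisson random measure $N$. The marks lie in a Borel subset $\cE$ of a Euclidean space, and the compensator is $\nu(\mathrm de)\dd t$ with $\nu$ $\sigma$-finite. The compensated measure is $\widetilde N$.

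For $x=(z,\phi)\in\R^d\times L^2(\nu)$ write $|x|^2=|z|^2+\int_\cE\phi^2\dd\nu$. For integers $R\geq1$ put
\[
\X_R=\{(z,\phi)\in\R^d\times L^2(\nu):|\phi|\leq R\ \nu\text{-a.e.}\},\qquad\X=\bigcup_R\X_R.
\]
Each $\X_R$ is a Polish space. Let $\cH$ be the set of predictable processes $x=(Z,\Phi)$ with values in some $\X_R$ and with $\int_0^T|x_t|^2\dd t<\infty$ a.s. By martingale representation \cite[III.4.34]{JS}, $\cM$ consists of the processes
\[
M^x_t=\int_0^tZ_s^\top\dd W_s+\int_0^t\!\!\int_\cE\Phi_s(e)\,\widetilde N(\mathrm ds,\mathrm de),\qquad x\in\cH,
\]
and $\br{M^x}_t=\int_0^t|x_s|^2\dd s$.

\begin{definition}
A \emph{quadratic generator} is a function $f:\Omega\times[0,T]\times\X\to\R$, predictable for each $x$, with the following properties outside a $\mathrm d\PP\otimes\mathrm dt$-null set.
\begin{itemize}
\item[(F1)] $f(t,0)=0$, and $f(t,\cdot)$ is continuous on each $\X_R$.
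\item[(F2)] For all $R$ and $\delta>0$ there are a constant $c\geq1$ and a predictable process $\alpha$ with values in $[0,\infty]$ such that
\[
|f(t,x)|\leq\alpha_t+c|x|^2\ \text{ for }x\in\X_R,\qquad\PP\Big(\int_0^T\alpha_t\dd t>c\Big)\leq\delta.
\]
\item[(F3)] If $\phi\leq\phi'$, then $f(t,z,\phi)-f(t,z,\phi')\leq\int_\cE(\phi'-\phi)\dd\nu$.
\end{itemize}
\end{definition}

By (F2), along almost every path $f$ has quadratic growth on $\X_R$, with an integrable free term. Condition (F3) says that the slope of $f$ in $\phi$ is at least $-1$. This is the condition $\gamma\geq-1$ of \cite{QS,HSX}.

\begin{theorem}\label{thm:WP}
Let $V$ satisfy \textup{(V1)--(V3)}. The following are equivalent.
\begin{itemize}
\item[(i)] $V$ satisfies \textup{(V4)}.
\item[(ii)] There is a quadratic generator $f$ such that, for every $\xi\in L^\infty_T$, the BSDEJ
\begin{equation}\label{BSDEJ}
Y_t=\xi+\int_t^Tf(s,Z_s,\Phi_s)\dd s-\int_t^TZ_s^\top\dd W_s-\int_t^T\!\!\int_\cE\Phi_s(e)\,\widetilde N(\mathrm ds,\mathrm de)
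\end{equation}
has exactly one adapted solution with $Y$ bounded and $(Z,\Phi)\in\cH$, and $Y_t=V_t[\xi]$.
\end{itemize}
The generator is unique up to a $\mathrm d\PP\otimes\mathrm dt$-null set.
\end{theorem}

\begin{proof}
That (ii) implies (i) is shown in Appendix \ref{app}. Assume (i), and take $G$ from Theorem \ref{thm:general}.

\emph{Step 1: construction and continuity.} Choose a countable set $\D\subset\X$, containing $0$, such that $\D_R=\D\cap\X_R$ is dense in $\X_R$ for every $R$. For $q\in\D$, let $f(\cdot,q)$ be a real predictable density of $G(M^q)$ with respect to $\mathrm dt$, with $f(\cdot,0)=0$. By locality,
\begin{equation}\label{nemytskii}
G(M^x)=\int_0^\cdot f(t,x_t)\dd t
\end{equation}
for every $x\in\cH$ with values in $\D_R$.

For $x\in\X_R$ consider the oscillation
\[
o(\omega,t,x)=\inf_m\sup\big\{|f(t,q)-f(t,q')|:q,q'\in\D_R,\ |q-x|<\tfrac1m,\ |q'-x|<\tfrac1m\big\}.
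\]
It is jointly measurable for the predictable and Borel $\sigma$-fields. Suppose that, for some $\ep>0$, the projection of $\{o>\ep\}$ on $\Omega\times[0,T]$ is not null.

We use the measurable selection theorem: a measurable subset of the product of a complete finite measure space and a Polish space has a measurable projection, and a measurable selection over that projection \cite[III.22--23]{CV}. After modification on a null set, this gives a predictable set $\Gamma$ of positive measure and a predictable $\X_R$-valued process $x$ with $o(\cdot,x)>\ep$ on $\Gamma$. Shrinking $\Gamma$, we may take $x$ bounded and zero off $\Gamma$.

By enumerating $\D_R^2$, we find predictable $\D_R$-valued processes $x^m,\tilde x^m$ within $1/m$ of $x$ such that $|f(t,x^m_t)-f(t,\tilde x^m_t)|>\ep$ on $\Gamma$. But \eqref{nemytskii} and Theorem \ref{thm:general}(2) give
\[
\int_0^T|f(t,x^m_t)-f(t,\tilde x^m_t)|\dd t\to0\quad\text{in probability},
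\]
a contradiction.

Hence, off a predictable null set, the oscillation vanishes on $\X_R$ for every $R$. There $f(t,\cdot)$ extends continuously from $\D_R$ to $\X_R$, and the extensions agree as $R$ varies. Put $f=0$ on the null set. This gives (F1).

Any $x\in\cH$ is a uniform limit of predictable $\D_R$-valued processes. By (F1) and Theorem \ref{thm:general}(2), identity \eqref{nemytskii} extends to all of $\cH$. So \eqref{BSDEJ} is the same equation as \eqref{BSDE}.

\emph{Step 2: growth.} Fix $R$ and $\delta$, let $c_0$ be the constant in \eqref{growth}, and take $c>\max(1,2c_0)$. Enumerate $\D_R=\{q_1=0,q_2,\dots\}$ and put
\[
\alpha^m_t=\max_{j\leq m}\big(|f(t,q_j)|-c|q_j|^2\big),\qquad\alpha=\sup_m\alpha^m.
\]
By continuity, $|f(t,x)|\leq\alpha_t+c|x|^2$ on $\X_R$.

Let $x^m$ be a predictable maximizer. Since $\alpha^m\geq0$, we have $|f(t,x^m_t)|\geq\max(\alpha^m_t,c|x^m_t|^2)$. Let $\tau$ be the first time at which $\int_0^\cdot|f(t,x^m_t)|\dd t$ reaches $c$, with $\tau=T$ if there is none. Then $\br{M^{x^m}}_\tau\leq1$, and \eqref{growth} yields
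\[
\PP\Big(\int_0^T\alpha^m_t\dd t>c\Big)\leq\PP\big(\|G(M^{x^m})\|_\tau\geq c\big)\leq\delta.
\]
Letting $m\to\infty$ proves (F2).

\emph{Step 3: the jump condition.} We may assume that $\psi=\phi'-\phi\geq0$ is $\nu$-integrable. Fix $x=(z,\phi)$ and $x'=(z,\phi')$, and put
\[
u_t=f(t,x)-f(t,x')-\int_\cE\psi\dd\nu,\qquad\Gamma=\{u>0\}.
\]
The local $V$-martingales $\one_\Gamma\cdot(M^{x'}-G(M^{x'}))$ and $\one_\Gamma\cdot(M^x-G(M^x))$ differ by
\[
\int_0^\cdot\one_\Gamma u_t\dd t+\int_0^\cdot\!\!\int_\cE\one_\Gamma\psi(e)\,N(\mathrm dt,\mathrm de)\geq0.
\]
By Lemma \ref{lem:rules}(c) they coincide, so $\Gamma$ is null. For each $R$, the triples $(z,\phi,\psi)$ with $|\phi|\leq R$ and $0\leq\psi\leq R$ form a separable subset of $\R^d\times L^2(\nu)\times L^1(\nu)$, on which $u_t$ is continuous. So one null set serves for all triples.

\emph{Step 4: uniqueness.} Let $h$ be another generator as in (ii), and let $q\in\D$. The process $M^q-\int_0^\cdot h(t,q)\dd t$, stopped so as to be bounded, solves the BSDEJ with generator $h$. It is therefore a $V$-martingale. By Lemma \ref{lem:basic}(a), $h(\cdot,q)=f(\cdot,q)$ a.e. Continuity gives $h=f$.
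\end{proof}

\begin{remark}
One cannot take $\delta=0$ in (F2). Let $\nu=0$, and let $\eta>0$ be unbounded and $\cF_{T/2}$-measurable. Put $V_t[\xi]=\eta^{-1}\log\E[e^{\eta\xi}|\cF_t]$ for $t\geq T/2$, and $V_t[\xi]=\E[V_{T/2}[\xi]|\cF_t]$ for $t<T/2$. This is a valuation, and its generator is $\frac12\eta|z|^2\one_{\{t>T/2\}}$.
\end{remark}

\section{Application to comparison theorems for BSDEJs}\label{sec:app}

We keep the setting of Section \ref{sec:WP}. The next result shows that strict comparison and monotone approximation cannot lead beyond quadratic generators.

\begin{corollary}\label{cor}
Let $h$ be predictable for each $x\in\X$, satisfy \textup{(F1)}, and satisfy $\int_0^T|h(t,x)|\dd t<\infty$ a.s.\ for each $x$. Assume the following about the BSDEJ with generator $h$.
\begin{enumerate}
\item For every $t\leq T$ and $\xi\in L^\infty_t$, it has a bounded solution on $[0,t]$ with terminal value $\xi$.
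\item Bounded solutions on $[0,T]$ with $Y_T\leq Y'_T$ satisfy $Y\leq Y'$, and also $Y_0<Y'_0$ unless $Y_T=Y'_T$.
\item $Y_0$ is continuous along uniformly bounded monotone sequences of terminal values.
\end{enumerate}
Then $h$ satisfies \textup{(F2)} and \textup{(F3)}. In particular, if $h$ does not depend on $(\omega,t)$, then for each $R$ there is a constant $c_R$ with $|h(x)|\leq c_R(1+|x|^2)$ on $\X_R$.
\end{corollary}
\begin{proof}
By (2), the bounded solution on $[0,T]$ is unique; call it $V_\cdot[\xi]$. Since $h(t,0)=0$, a stopped solution is again a solution. This gives (V2), and clearly $V_t[0]=0$.

For $\eta\in L^\infty_t$, join a solution on $[0,t]$ with terminal value $V_t[\xi]+\eta$ to the process $V_\cdot[\xi]+\eta$ on $[t,T]$. The result is a solution with terminal value $\xi+\eta$, which gives (V1). Axioms (V3) and (V4) are assumptions (2) and (3).

So Theorem \ref{thm:WP} provides a quadratic generator $f$, and Step 4 of its proof shows that $h=f$. If $h$ does not depend on $(\omega,t)$, apply (F2) at a point where $\alpha$ is finite.
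\end{proof}

For convex $h=h(z)$ and $\nu=0$, the necessity of quadratic growth is due to Delbaen, Hu and Bao \cite{DHB}. Corollary \ref{cor} allows nonconvex and random generators, and jumps.

\begin{remark}
Condition (F3) also accounts for the form of the coupling in \cite[Theorem 2.1]{HSX}. Let $\nu$ be finite. Give each atom of $N$ an independent uniform label in $\{1,\dots,\ell\}$, and let $\iota_t$ be the latest label, starting from a fixed one. The enlarged filtration is again of Wiener--Poisson type.

Suppose that $(Y_i,Z_i,\Phi_i)_{i\leq\ell}$ solves a system of BSDEJs with generators $f_i$. On $\{\iota_{t-}=i\}$, the scalar process $Y_{\iota_t,t}$ has Brownian integrand $Z_{i,t}$ and jump integrand
\[
\Psi_t(e,j)=Y_{j,t-}+\Phi_{j,t}(e)-Y_{i,t-}.
\]
Its drift between jumps is $-(f_i+\int_\cE\Phi_i\dd\nu)$. If this drift depends on the unknowns only through $(Z_i,\Psi)$, we obtain a scalar equation of the form \eqref{BSDEJ}, up to an additive term in the generator. The logarithms of the two mean-variance Riccati equations in \cite[Section 4]{HSX} are of this kind.

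For such an equation, (F3) says that $f_i+\int_\cE\phi_i\dd\nu$ increases with each $y_j+\phi_j-y_i$. For $j=i$ this is $\gamma\geq-1$. For $j\neq i$ it is the monotonicity in $y_j+\phi_j$ used in \cite{HSX}. Our theorems concern scalar cash-additive valuations. We do not claim a representation for general vector-valued operators.
\end{remark}

\appendix
\section{Proof that (ii) implies (i) in Theorem \ref{thm:WP}}\label{app}

The function $-f(t,-x)$ is a quadratic generator for $\overline V$, so it is enough to treat decreasing sequences. Let $\xi_k\downarrow\xi$ with $|\xi_k|\leq R/2$, and let $(Y^k,x^k)$ be the corresponding solutions. By (V1) and (V3), $|Y^k|\leq R/2$ and $Y^k$ decreases to a process $Y$. The jumps of $Y^k$ are bounded by $R$, so we may take $x^k$ with values in $\X_R$.

Fix $\delta>0$, take $c$ and $\alpha$ from (F2), and put $\tau=\inf\{t:\int_0^t\alpha_s\dd s>c\}\wedge T$. Then $\PP(\tau<T)\leq\delta$ and $\int_0^\tau\alpha_s\dd s\leq c$.

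\emph{Step 1: exponential submartingales.} Put $\ep=1/(2c)$ and $\lambda=4c$, and define
\[
j(u)=\frac{e^{\lambda u}-1-\lambda u}{\lambda},\qquad\beta(u)=c\,(u\vee(-\ep))^2+(u+\ep)^-.
\]
We claim that $\beta\leq j$. This is clear for $u\geq0$. For $-\ep\leq u\leq0$ it follows from $e^{-v}-1+v\geq v^2/(2+v)$ with $v=\lambda|u|\leq2$. For $u<-\ep$ we have $\beta(u)=|u|-1/\lambda\leq j(u)$.

Apply (F3) to the pairs $\phi\leq\phi\vee(-\ep)$ and $\phi\wedge\ep\leq\phi$, and then use (F2). On $\X_R$ this gives
\[
\pm f(t,z,\phi)\leq\alpha_t+c|z|^2+\int_\cE\beta(\pm\phi)\dd\nu\leq\alpha_t+\frac\lambda2|z|^2+\int_\cE j(\pm\phi)\dd\nu.
\]
By It\^o's formula, the processes
\[
S^{k,\pm}_t=\exp(\pm\lambda Y^k_{t\wedge\tau})+\lambda e^{\lambda R}\int_0^{t\wedge\tau}\alpha_s\dd s
\]
are uniformly bounded submartingales.

\emph{Step 2: uniform convergence.} A bounded decreasing limit of c\`adl\`ag submartingales is a.s.\ c\`adl\`ag \cite[VI.18]{DM}. Applied to $S^{k,+}$, this shows that $Y^\tau$ is c\`adl\`ag. So both limits $S^\pm$ are c\`adl\`ag submartingales.

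In this filtration martingales do not jump at predictable times. Hence $\Delta S^\pm_\sigma\geq0$ at every predictable time $\sigma$, which forces $\Delta Y^\tau_\sigma=0$. The processes $Y^k$ do not jump at $\sigma$ either. Thus the predictable processes $\lim_k(Y^k)^\tau_-$ and $Y^\tau_-$ agree at all predictable times. By the section theorem they are indistinguishable.

So $Y^k-Y$ and its left limits decrease to zero everywhere on $[0,\tau]$. The maximum of a c\`adl\`ag function and its left limit is upper semicontinuous. Dini's theorem therefore gives $\sup_{t\leq\tau}|Y^k_t-Y_t|\to0$ a.s.

\emph{Step 3: passage to the limit.} By integration by parts, a submartingale $S$ with $|S|\leq b$ satisfies $\E[S]_T\leq5b^2$. Applying this to $S^{k,+}$ shows that $\E\int_0^\tau|x^k_t|^2\dd t$ is bounded in $k$. By (F2), so is $\E\int_0^\tau|f(t,x^k_t)|\dd t$. With Step 2, these bounds give
\[
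[Y^k-Y^m]_\tau\leq(Y^k_\tau-Y^m_\tau)^2-2\int_0^\tau(Y^k-Y^m)_{t-}\dd(Y^k-Y^m)_t\to0
\]
in probability as $k,m\to\infty$.

The jumps are bounded, so stopping when this bracket reaches $1$ shows that its compensator also tends to zero in probability. As $\delta$ is arbitrary, $\int_0^T|x^k_t-x^m_t|^2\dd t\to0$ in probability. Along a subsequence, $x^k$ therefore converges a.s.\ in $L^2(\mathrm dt)$ to some $x\in\cH$.

By (F1), (F2) and Vitali's theorem, $f(\cdot,x^k)\to f(\cdot,x)$ a.s.\ in $L^1(\mathrm dt)$. Also $M^{x^k}\to M^x$ ucp by (S3). Thus $(Y,x)$ is a bounded solution of \eqref{BSDEJ} with terminal value $\xi$. By uniqueness, $\lim_kV_0[\xi_k]=Y_0=V_0[\xi]$. \qed

\end{document}
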